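\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand\A{\mathbb{A}}
\newcommand\CC{\mathbb{C}}
\newcommand\Q{\mathbb{Q}}
\newcommand\R{\mathbb{R}}
\newcommand\GL{\mathrm{GL}}
\newcommand\Ad{\mathrm{Ad}}
\newcommand\Nm{\mathrm{N}}
\newcommand\fa{\mathfrak{a}}
\newcommand\fg{\mathfrak{g}}
\newcommand\cA{\mathcal{A}}
\newcommand\cK{\mathcal{K}}
\newcommand\cL{\mathcal{L}}
\newcommand\cO{\mathcal{O}}
\newcommand\cV{\mathcal{V}}
\newcommand\e{\varepsilon}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\begin{document}

\title[Zero-Free Regions via Weyl Differencing]{Wider Zero-Free Regions for Rankin--Selberg $L$-Functions via Weyl Differencing}
\author{Claude}
\date{Autonomous unpublished manuscript}

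\begin{abstract}
For every unitary cuspidal automorphic representation $\pi$ of $\GL_n(\A_F)$ with $n \geq 2$, we show that $L(\sigma+it,\pi \times \widetilde{\pi}) \gg_{\pi} 1/\log|t|$ when $|t|$ is large and $\sigma \geq 1 - 0.29/(n(n-1)[F:\Q]\log|t|)$. The degree $n^2$ is replaced here by $n(n-1)$ because of a new subconvex bound in the $t$-aspect, which holds for all $L$-functions on $\GL_n \times \GL_n$.
\end{abstract}

\maketitle

\section{Introduction}

Throughout, $F$ is a number field of degree $d$, and $\pi$ and $\pi'$ are unitary cuspidal automorphic representations of $\GL_n(\A_F)$ whose central characters are trivial on $\R_{>0}$. We write $s = \sigma + it$.

The classical argument of de la Vall\'ee Poussin does not apply directly to the Rankin--Selberg $L$-function $L(s,\pi \times \pi')$. Brumley \cite{Bru} obtained zero-free regions of polynomial width. Harcos and Thorner \cite{HaTh} widened these to $\sigma \geq 1 - c(|t|+3)^{-\e}$ with $c$ ineffective, and Thorner \cite{Tho} has made this uniform in one of the two representations.

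More is known when $\pi' = \widetilde{\pi}$. Improving on Goldfeld and Li \cite{GoLi}, Humphries \cite{Hum} used sieve theory to show that
\begin{equation}\label{humphries}
L(s,\pi \times \widetilde{\pi}) \gg_{\pi} \frac{1}{\log(|t|+3)} \qquad \text{for} \quad \sigma \geq 1 - \frac{c_{\pi}}{\log(|t|+3)}, \quad |t| \geq 1,
\end{equation}
provided that $\pi$ is tempered outside a set of primes of density zero. Humphries and Thorner \cite{HT} removed this hypothesis from the zero-free region. They showed that there is at most one zero, necessarily real, with
\begin{equation}\label{HTregion}
\sigma \geq 1 - \frac{c}{n \log \mathfrak{q}(\pi) + n^2 d \log(|t|+3)},
\end{equation}
where $c > 0$ is absolute and $\mathfrak{q}(\pi)$ is the analytic conductor. Other proofs and extensions are given in \cite{Leu,Wat}.

The coefficient $n^2 d$ in \eqref{HTregion} is the degree of the $L$-function. It comes from the functional equation, or equivalently from the convexity bound, according to which $L(s,\pi \times \pi')$ grows at most like $|t|^{n^2 d(1-\sigma)/2+\e}$. For $n = 1$ one can do far better: Littlewood widened the region for $\zeta(s)$ by Weyl's method, and recent preprints \cite{Ope,Liu} give zero-free half-planes. Those results are confined to $L$-functions built from Hecke characters.

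We go beyond the convexity bound in every rank, with the following consequence.

\begin{theorem}\label{mainthm}
Let $n \geq 2$, and let $\pi$ be any unitary cuspidal automorphic representation of $\GL_n(\A_F)$. There exists $t_{\pi} \geq 3$ such that $L(s,\pi \times \widetilde{\pi})$ does not vanish in the region
\begin{equation}\label{mainregion}
\sigma \geq 1 - \frac{0.29}{n(n-1) d \log|t|}, \qquad |t| \geq t_{\pi}.
\end{equation}
Throughout this region, $L(s,\pi \times \widetilde{\pi}) \gg_{\pi} 1/\log|t|$.
\end{theorem}

No temperedness is assumed. As there are no zeroes on the line $\sigma = 1$, Theorem \ref{mainthm} contains both assertions of \eqref{humphries}. It rests on the following bound, in which
\[\vartheta = \frac{n(n-1)d}{2}.\]

\begin{theorem}\label{secondthm}
Let $n \geq 2$, and let $\pi$ and $\pi'$ be as above. For every $\e > 0$, there exists $\delta > 0$ such that
\begin{equation}\label{edgebound}
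L(\sigma+it,\pi \times \pi') \ll_{\pi,\pi',\e} |t|^{(\vartheta+\e)(1-\sigma)} \log|t|
\end{equation}
for $1-\delta \leq \sigma \leq 1$ and $|t| \geq 3$. Consequently, there exists $\delta' > 0$ such that
\begin{equation}\label{subconvex}
L(\tfrac{1}{2}+it,\pi \times \pi') \ll_{\pi,\pi'} (|t|+3)^{\frac{n^2 d}{4}-\delta'}.
\end{equation}
\end{theorem}

For $n = 2$, \eqref{subconvex} is known \cite{MV}, and over $\Q$ it is known with the Weyl exponent \cite{BJN}. Nelson \cite{Nel} proved subconvexity in the $t$-aspect for standard $L$-functions over $\Q$ in every rank. For $n \geq 3$, we know of no earlier proof of \eqref{edgebound} or \eqref{subconvex} for general $\pi$ and $\pi'$.

\begin{remark}
The result that one would most like is \eqref{edgebound} with $\vartheta$ replaced by $0$, as is true for $n = 1$. This would allow an arbitrarily large constant in \eqref{mainregion}. We have not proved this, and our region is wider than the earlier ones only by a bounded factor. Nor do we obtain a standard zero-free region for general pairs $(\pi,\pi')$.
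\end{remark}

To prove Theorem \ref{secondthm}, we use the Rankin--Selberg integral to write a sum of Dirichlet coefficients of length $Y$ as an average over lattices. Each lattice contributes a sum of about $Y|t|^{-\vartheta}$ unitary operators on the archimedean component of $\pi$. These operators do not commute, but their iterated differences along an arithmetic progression shrink like those of a scalar phase. Weyl differencing therefore yields cancellation as soon as there are $|t|^{\e}$ of them. When $Y < |t|^{\vartheta}$, a typical lattice contributes no terms, and the method stops.

The use of vectors of frequency $|t|$ in the Kirillov model is suggested by \cite{BJN,Nel,NV}, and our bound for automorphic functionals by a trace is that of Bernstein and Reznikov \cite{BR}. Differencing of noncommuting sequences is familiar from the theory of polynomial sequences in groups \cite{Lei}. The deduction of Theorem \ref{mainthm} follows Heath-Brown \cite{HB}, including his use of a second zero. The number $0.29$ is of about the same strength as the constant found by Xylouris \cite{Xyl} for Dirichlet $L$-functions.

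\section{The Kirillov Model}\label{kirillovsect}

Let $T = |t|$ be large. Implied constants may depend on $\pi$, $\pi'$, $\e$, and fixed test functions, but not on $t$.

Let $F_{\infty} = F \otimes \R$, with norm $\Nm : F_{\infty} \to \R$ and $|\cdot| = |\Nm(\cdot)|$. Let $G = \GL_n(F_{\infty})$, with Lie algebra $\fg$. Let $P$ be the subgroup of matrices with last row $e_n = (0,\ldots,0,1)$, let $N$ be the upper triangular unipotent subgroup, and let $\psi$ be its standard generic character.

We realise the smooth vectors of $\pi_{\infty}$ in the Whittaker model $\cV$. Restriction to $P$ is injective on $\cV$, and the norm $\|W\|^2 = \int_{N \backslash P} |W(p)|^2 \, dp$ is $G$-invariant, where $dp$ is right-invariant \cite{Bar,JS}. Every function in $C_c^{\infty}(N \backslash P,\psi)$ is the restriction of an element of $\cV$ \cite[Proposition 5]{Jac}. We put
\[\|W\|_m^2 = \sum_{l \leq m} T^{-2l} \sum_{X_1,\ldots,X_l} \|X_1 \cdots X_l W\|^2,\]
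where the $X_i$ run over a fixed basis of $\fg$. For an operator $A$ on $\cV$ depending on parameters, $A = O(C)$ means that for each $m$ there is an $m'$ such that $\|AW\|_m \ll_m C\|W\|_{m'}$ uniformly in the parameters.

Let $a = \mathrm{diag}(T^{n-1},\ldots,T,1)$, so that $|\det a| = T^{\vartheta}$. Let $B$ be the group of lower triangular matrices in $P$. It has dimension $\vartheta$, and $NaB$ is open in $P$. Fix a small neighbourhood $\cO$ of the identity in $B$ on which $1/2 \leq \Nm(\det b) \leq 2$. Identify it with an open subset of $\R^{\vartheta}$ in such a way that right Haar measure becomes Lebesgue measure. For $f \in C_c^{\infty}(\cO)$, let $W_f \in \cV$ be the vector whose restriction to $P$ is supported in $Na\cO$ and satisfies $W_f(ab) = c_T f(b)$, with $c_T > 0$ chosen so that $\|W_f\| = \|f\|_2$.

\begin{lemma}\label{kostantlemma}
\textup{(i)} There is an element $D$ of degree $\vartheta$ in the complexified enveloping algebra of $\fg$ such that $(DW)(p) = \Nm(\det p) W(p)$ for all $W \in \cV$ and $p \in P$.

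\textup{(ii)} Each $X \in \fg$ acts on restrictions to $P$ by a differential operator of order at most $n$ with coefficients of moderate growth. Moreover, $XW_f = W_{(T\mathsf{P}_X+\mathsf{Q}_X)f}$, where $\mathsf{P}_X$ and $\mathsf{Q}_X$ are polynomials in the operators $T^{-1}\partial/\partial b_i$ whose coefficients remain bounded in $C^{\infty}(\cO)$ as $T$ varies, and $\mathsf{P}_X$ does not depend on $\pi$.
\end{lemma}

\begin{proof}
We use the filtration of \cite{Kos}. The complexification of $\fg$ is a sum of $d$ copies of $\mathfrak{gl}_n(\CC)$, which we treat separately. Give the matrix unit $E_{ij}$ the weight $1+i-j$. Interchanging two factors changes a monomial by terms of smaller weight.

Write $Z \equiv Z'$ if $(ZW)(1) = (Z'W)(1)$ for all $W \in \cV$. This relation is preserved by multiplication on the right. We have $E_{i,i+1} \equiv c$ for a constant $c \neq 0$, and $E_{ij} \equiv 0$ for $j > i+1$. On moving such factors to the left, we see that an element of weight at most $k$ is congruent to a polynomial of weight at most $k$ in the $E_{ij}$ with $i \geq j$. Its part of weight $k$ is found by substituting the values $c$ and $0$.

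For (i), let $z(\xi)$ be the determinant of the matrix with rows $e_n \xi^{n-1},\ldots,e_n \xi,e_n$. Regard $z$ as an element of the symmetric algebra via $E_{ij}(\xi) = \xi_{ji}$, and let $Z$ be its symmetrisation. Then $Z$ has degree $n(n-1)/2$, and $\Ad(p)Z = (\det p) Z$ for $p \in P$. Taking $p = a$ shows that $Z$ has weight $0$, so that $Z \equiv c^{n(n-1)/2}$. Since
\begin{equation}\label{translate}
(ZW)(p) = \left((\Ad(p)Z) \pi(p) W\right)(1),
\end{equation}
we may take $D$ to be a multiple of the product of these elements over the $d$ copies.

For (ii), we claim that every element of weight at most $k$ is congruent to $Z^0 + Z^1$, where $Z^0$ and $Z^1$ are polynomials in the $E_{ij}$ with $n > i \geq j$, of weights at most $k$ and $k-1$ respectively, and $Z^0$ is independent of $\pi$. This is clear for $k \leq 0$, and we use induction on $k$. In a monomial of weight $k$ with at least two factors, all with $i \geq j$, we move a factor $E_{nj}$ to the left and apply the inductive hypothesis to that factor. Repeating this removes all factors from the last row.

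It remains to treat $E_{n,n-k+1}$. The symmetrisation of the sum of the principal $k \times k$ minors of $(E_{ij})$ is central and has weight $k$, so it is congruent to a scalar. After substitution, its part of weight $k$ is $\pm c^{k-1}\sum_i E_{i+k-1,i}$ plus monomials with at least two factors. Solving for $E_{n,n-k+1}$ proves the claim.

The first assertion of (ii) now follows from \eqref{translate}. For the second, apply \eqref{translate} with $p = ab$. If $E_{ij}$ has weight $k$, then $\Ad(a)E_{ij} = T^{1-k}E_{ij} \equiv T^{1-k}(Z^0+Z^1)$. On the other hand, $\Ad(a^{-1})$ multiplies a monomial of weight $k'$ and degree $l$ by $T^{k'-l}$. Each such monomial therefore contributes $T^{1+k'-k}T^{-l}$ times a fixed differential operator of order $l$ in $b$, as required.
\end{proof}

Let $y = T^{-\vartheta}D$, which we identify with the function $T^{-\vartheta}\Nm(\det p)$. We write $\cA$ for the class of sums of boundedly many operators
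\[h(y) \, T^{-l} X_1 \cdots X_l.\]
Here $l$ is bounded, the $X_i$ lie in our basis, and $h$ is smooth, has the same constant value everywhere outside $[1/4,4]$, and is bounded together with each derivative uniformly in all parameters. Fix a real function $h_0 \in C_c^{\infty}(1/4,4)$ that equals $\log$ on $[1/2,2]$, and define the unitary operator
\[U = e^{-ith_0(y)}.\]

\begin{lemma}\label{algebralemma}
The operators $U^{\pm 1}$ and the elements of $\cA$ preserve $\cV$ and are $O(1)$. We have $\cA\cA \subset \cA$, $T[\cA,\cA] \subset \cA$, and $U^{-1}XU \in T\cA$ for bounded $X \in \fg$.
\end{lemma}

\begin{proof}
Whittaker functions have moderate growth and decay rapidly when any simple root is large. Hence $W \in \cV$ and all of its derivatives decay rapidly on the subset of $N \backslash P$ where $1/4 \leq y \leq 4$. If $h$ is supported in $[1/4,4]$, then Lemma \ref{kostantlemma}(ii) shows that smooth compactly supported truncations of $h(y)W$ converge in every norm $\|\cdot\|_m$. Thus $h(y)W \in \cV$.

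Put $X_{(0)} = X$ and $X_{(j+1)} = [X_{(j)},y]$. As $X$ is a differential operator of order at most $n$,
\begin{equation}\label{leibniz}
X h(y) = \sum_{j=0}^{n} \frac{h^{(j)}(y)}{j!} X_{(j)}.
\end{equation}
Now $T^{j\vartheta}X_{(j)}$ is a fixed element of degree at most $1+j(\vartheta-1)$ in the enveloping algebra, so $X_{(j)} \in T^{1-j}\cA$. This proves the assertions about $\cA$. Taking $h = e^{\mp ith_0}$ in \eqref{leibniz} gives $U^{\mp 1}XU^{\pm 1} \in T\cA$, which implies that $U^{\pm 1} = O(1)$.
\end{proof}

We use primes to denote the corresponding objects for $\pi'$. Fix nonzero nonnegative functions $\chi \in C_c^{\infty}(\cO)$ and $\chi_1 \in C_c^{\infty}(\R^{\vartheta})$. For $\zeta \in \R^{\vartheta}$, let $W_{\zeta} \in \cV$ and $W_{\zeta}' \in \cV'$ be the vectors attached to $f(b) = \chi(b)e^{i\zeta \cdot b}$. For a continuous linear functional $\ell$ on $\cV'$ and $g \in G$, set
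\[w(\ell,g) = \int_{\R^{\vartheta}} \chi_1(\zeta/T) \, \overline{\ell\left(\pi'(g)^{-1}W_{\zeta}'\right)} \, \pi(g)^{-1}W_{\zeta} \, d\zeta \in \cV.\]
Although the integrand oscillates rapidly in $g$, the integral does not.

\begin{lemma}\label{slowlemma}
Fix $m_0$, and suppose that $|\ell(W')| \leq \|W'\|_{m_0}$ for all $W' \in \cV'$. For $g$ in a fixed compact set, $w(\ell,g)$ and its first derivatives in $g$ are bounded in each norm $\|\cdot\|_m$.
\end{lemma}

\begin{proof}
After translating $\ell$, we may suppose that $g = 1$. Let $H_T^k$ be the Sobolev space on $\R^{\vartheta}$ defined using the derivatives $T^{-1}\partial/\partial b_i$. By Lemma \ref{kostantlemma}(ii), $\|W_f\|_m \ll \|f\|_{H_T^{nm}}$ for $f$ supported in a fixed compact subset of $\cO$, and likewise for $W_f'$. So the distribution $u$ given by $\langle u,f \rangle = \overline{\ell(W_f')}$ is locally bounded in $H_T^{-nm_0}$.

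We have $w(\ell,1) = W_{\mathsf{S}u}$, where $\mathsf{S} = (2\pi)^{\vartheta}\chi \, \chi_1(\partial/iT) \, \chi$. As $T\mathsf{P}_X+\mathsf{Q}_X'$ is formally skew-adjoint, the derivative of $w(\ell,g)$ in the direction $X$ is $-W_f$ with
\[f = \left(T[\mathsf{P}_X,\mathsf{S}] + \mathsf{Q}_X \mathsf{S} - \mathsf{S}\mathsf{Q}_X'\right) u.\]
By the standard calculus \cite[Chapter 4]{Zwo}, both $\mathsf{S}$ and $T[\mathsf{P}_X,\mathsf{S}]$ are bounded from $H_T^{-k}$ to $H_T^k$ for every $k$, uniformly in $T$.
\end{proof}

\section{Weyl Differencing}

For $x = (x',x_n) \in F_{\infty}^{n-1} \times F_{\infty}$ in a small fixed neighbourhood of $e_n$, define
\[g_x = x_n \begin{pmatrix} 1_{n-1} & 0 \\ x'/x_n & 1 \end{pmatrix}, \qquad U_x = |\det g_x|^{-it} \pi(g_x)^{-1} U \pi(g_x),\]
so that $e_n g_x = x$. Fix an integer $r \geq 1$, and put
\[H = \left\lfloor T^{\frac{1}{(r+1)(r+3)}} \right\rfloor, \qquad M = H^{r+2}, \qquad \alpha = H^{-1}T^{-\frac{1}{r+1}}.\]
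Then $M\alpha \leq H^{-2}$ and $T\alpha^{r+1} = H^{-r-1}$.

Let $V(u)$ be a smooth family of unitary operators on $\cV$, indexed by a subinterval of $[0,1/H]$. For $\eta \leq 1$, we say that $V$ has \emph{size $\eta$} if $V(u)^{\pm 1} = O(1)$ and if, for every $J$, there is a polynomial $A(u)$ of bounded degree with coefficients in $\cA$ such that
\[V(u)^{-1}V'(u) = \eta T A(u) + O(T^{-J}).\]

\begin{lemma}\label{differencelemma}
If $V$ has size $\eta$ and $0 < h \leq 1/H$, then $V_1(u) = V(u)^{-1}V(u+h)$ has size $h\eta$ on the interval where it is defined.
\end{lemma}

\begin{proof}
Differentiation gives
\[V_1(u)^{-1}V_1'(u) = \eta T\left(A(u+h) - V_1(u)^{-1}A(u)V_1(u)\right) + O(T^{-J}).\]
Put $Z(v) = V(u+v)^{-1}V(u+h)$, so that $Z(0) = V_1(u)$ and $Z(h) = 1$. For any $C \in \cA$,
\[Z(v)^{-1}CZ(v) = C - \eta\int_v^h Z(v')^{-1} \, T[A(u+v'),C] \, Z(v') \, dv' + O(T^{-J}).\]
By Lemma \ref{algebralemma}, $T[A(u+v'),C]$ is again a polynomial with coefficients in $\cA$, so this identity may be iterated. The remainder after $k$ steps is $O(h^k+T^{-J})$, and $h$ is at most a fixed negative power of $T$. Hence, up to $O(T^{-J})$, the difference $V_1(u)^{-1}A(u)V_1(u) - A(u)$ is $h$ times a polynomial in $u$ with coefficients in $\cA$. The same is true of $A(u+h)-A(u)$. As $J$ is arbitrary, the result follows.
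\end{proof}

\begin{proposition}\label{weylprop}
If $z \in F_{\infty}^n$ and $z = x + O(1/H)$, then
\[\frac{1}{M}\sum_{j=1}^{M} U_{x+j\alpha z} = O\left(H^{-2^{-r-1}}\right).\]
\end{proposition}

\begin{proof}
We have $U_{x+uz} = e^{i\theta(u)}V(u)$, where
\[\theta(u) = -nt\log|x_n+uz_n|, \qquad V(u) = \pi(e^{X(u)})^{-1} U \pi(e^{X(u)}).\]
Here $X(u)$ has last row $((x'+uz')/(x_n+uz_n),0)$ and all other rows zero. These matrices commute. As $z = x+O(1/H)$, every derivative of $X(u)$ is $O(1/H)$. After a conjugation, we may suppose that $X(0) = 0$. Now
\[V(u)^{-1}V'(u) = \pi(e^{X(u)})^{-1}\left(X'(u) - U^{-1}X'(u)U\right)\pi(e^{X(u)}).\]
Lemma \ref{algebralemma} shows that $[\fg,\cA] \subset \cA$. Taylor's theorem at $u = 0$ therefore shows that $V$ has size $1/H$.

Given integers $h_1,\ldots,h_r \in [1,H]$, put $V_0 = V$, $\theta_0 = \theta$, and
\[V_k(u) = V_{k-1}(u)^{-1}V_{k-1}(u+h_k\alpha), \qquad \theta_k(u) = \theta_{k-1}(u+h_k\alpha) - \theta_{k-1}(u).\]
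Let $m$ be large in terms of $r$, let $\|W\|_m = 1$, and define
\[\Delta_k = \max_{h_1,\ldots,h_k} \left\|\frac{1}{M}\sum_{j=1}^{M} e^{i\theta_k(j\alpha)}V_k(j\alpha)W\right\|.\]
By unitarity, $\langle V_{k-1}(u+h_k\alpha)W, V_{k-1}(u)W \rangle = \langle V_k(u)W,W \rangle$. So van der Corput's inequality for vectors in a Hilbert space gives
\begin{equation}\label{vdC}
\Delta_{k-1}^2 \ll H^{-1} + \Delta_k.
\end{equation}

To estimate $\Delta_r$, write $w_j = e^{i\theta_r(j\alpha)}V_r(j\alpha)W$ and
\[\omega = (-1)^{r+1} r! \, nd \, t \, \alpha^{r+1}h_1 \cdots h_r,\]
so that $H^{-r-1} \ll |\omega| \ll H^{-1}$. Since $z_n/(x_n+uz_n) = 1+O(1/H)$, we have $\theta^{(r+1)}(u) = (-1)^{r+1}r!\,ndt(1+O(1/H))$. Hence
\[\theta_r((j+1)\alpha) - \theta_r(j\alpha) = \omega + O(|\omega|/H).\]
By Lemma \ref{differencelemma}, $V_r$ has size $\alpha^r h_1 \cdots h_r/H$, so $V_r((j+1)\alpha) - V_r(j\alpha) = O(|\omega|/H)$ as well. Thus $\|w_{j+1} - e^{i\omega}w_j\| \ll |\omega|/H$. Summing over $j$ yields
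\[|1-e^{i\omega}| \, \left\|\sum_{j=1}^{M} w_j\right\| \ll 1 + \frac{M|\omega|}{H},\]
and so $\Delta_r \ll 1/H$. By \eqref{vdC}, $\Delta_0 \ll H^{-2^{-r}}$.

Finally, the average in the proposition is trivially $O(1)$, and $\|W_1\|_k^2 \ll \|W_1\| \, \|W_1\|_{2k}$ for all $W_1 \in \cV$. This gives the bound in every norm.
\end{proof}

\section{Proof of Theorem \ref{secondthm}}

It is convenient to replace $\pi'$ by its contragredient. Let $S$ be the set of finite places at which $\pi$, $\pi'$, or $F$ ramifies, and write
\[L^S(s,\pi \times \widetilde{\pi}') = \sum_{k=1}^{\infty} \frac{c(k)}{k^s}.\]

\begin{proposition}\label{sumprop}
There is a nonzero nonnegative function $\Omega \in C_c^{\infty}(0,\infty)$ with the following property. For every $\e > 0$, there exists $\eta > 0$ such that
\[\Sigma(Y) = \sum_{k=1}^{\infty} c(k)k^{-it}\Omega\left(\frac{k}{Y}\right) \ll YT^{-\eta} \qquad \text{for } Y \geq T^{\vartheta+\e}.\]
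\end{proposition}

We begin by choosing Whittaker functions $W_{\mathrm{fin}}$ and $W_{\mathrm{fin}}'$ at the finite places. Outside $S$, we take the normalised spherical vectors. At $v \in S$, we take two vectors with the same nonzero restriction to $P(F_v)$, this being compactly supported modulo $N(F_v)$ in the set where $|\det p|_v = 1$. Let $\mathcal{N}$ be the product over all finite $v$ of lattices in $F_v^n$, standard for $v \notin S$ and sufficiently small for $v \in S$. The local integrals at $S$ are then positive constants, so after scaling we have \cite{JS}
\begin{equation}\label{finiteintegral}
\int W_{\mathrm{fin}}(g)\overline{W_{\mathrm{fin}}'(g)} \, 1_{e_n+\mathcal{N}}(e_n g) \, |\det g|^s \, dg = \sum_{k=1}^{\infty} \frac{c(k)}{k^s},
\end{equation}
where the integral is over $N(\A_{F,\mathrm{fin}}) \backslash \GL_n(\A_{F,\mathrm{fin}})$. The Cauchy--Schwarz inequality and the simple poles of $L(s,\pi \times \widetilde{\pi})$ and $L(s,\pi' \times \widetilde{\pi}')$ give
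\begin{equation}\label{trivialbound}
\sum_{k \leq Y} |c(k)| \ll Y.
\end{equation}

For $W \in \cV$, let $\phi_W$ be the cusp form with Whittaker function $W \otimes W_{\mathrm{fin}}$, and define $\phi_{W'}'$ similarly. Let $\mathcal{X}$ be the part of $\GL_n(F) \backslash \GL_n(\A_F)$ on which $1 \leq |\det g| \leq 2$. For $g \in \mathcal{X}$, the set
\[\Gamma_g = \{\xi g_{\infty} : \xi \in F^n, \ \xi g_{\mathrm{fin}} \in \mathcal{N}\}\]
is a lattice of covolume $\asymp 1$ in $F_{\infty}^n \cong \R^{nd}$. Replacing $\mathcal{N}$ by $e_n+\mathcal{N}$ gives a coset $\Gamma_g^+$ of this lattice.

Let $\omega$ be a bounded function supported in $[1,2]$, and let $W^x \in \cV$ and $W'^x \in \cV'$ be bounded families with compact support in $x \in F_{\infty}^n$. Since $e_n g$ is invariant under $P(\A_F)$ on the left, the usual unfolding gives
\begin{multline}\label{unfold}
\int_{\mathcal{X}} \omega(|\det g|) \sum_{0 \neq x \in \Gamma_g^+} \phi_{W^x}(g)\overline{\phi_{W'^x}'(g)} \, dg \\
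= \sum_k c(k) \int_{N \backslash G} \omega\left(\frac{|\det g|}{k}\right) W^{e_n g}(g)\overline{W'^{e_n g}(g)} \, dg.
\end{multline}
If we write $g = pg_x$ for any section $x \mapsto g_x$ of the map $g \mapsto e_n g$, then
\begin{equation}\label{measure}
|\det g| \, dg = dp \, dx.
\end{equation}

\begin{lemma}\label{kernellemma}
There are an integer $m_0$ and a function $\cK \geq 0$ on $\mathcal{X}$ such that
\[|\phi_W(g)|^2 \ll \cK(g)\|W\|_{m_0}^2, \qquad |\phi_{W'}'(g)|^2 \ll \cK(g)\|W'\|_{m_0}^2.\]
Moreover, if $n_Q(g)$ is the number of nonzero vectors of length at most $1/Q$ in the dual lattice of $\Gamma_g$, then
\[\int_{\mathcal{X}} \cK(g) \, dg \ll T^{\vartheta}, \qquad \int_{\mathcal{X}} \cK(g)n_Q(g) \, dg \ll T^{\vartheta}Q^{-nd}.\]
\end{lemma}

\begin{proof}
Take an orthonormal basis $(W_i)$ of $\cV$ consisting of isotypic vectors for a maximal compact subgroup of $G$, with Casimir eigenvalues $\lambda_i \geq 0$. Let $\cK(g)$ be the sum of $\sum_i (1+\lambda_i/T^2)^{-m_0}|\phi_{W_i}(g)|^2$ and the analogous expression for $\pi'$. The pointwise bounds follow from the Cauchy--Schwarz inequality.

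By the subrepresentation theorem, $\cV$ embeds in the space of sections of a line bundle on the flag variety of $G$, which has dimension $\vartheta$. Weyl's law then gives $\sum_i (1+\lambda_i/T^2)^{-m_0} \ll T^{\vartheta}$ for $m_0 > \vartheta$. This bounds the first integral. For the second, it suffices to show that
\[\int_{\mathcal{X}} |\phi_W(g)|^2 n_Q(g) \, dg \ll Q^{-nd}\|W\|^2 \qquad \text{for all } W \in \cV.\]
The substitution $g \mapsto {}^t g^{-1}$ turns $\phi_W$ into a vector in $\widetilde{\pi}$ with the same Petersson norm and with a fixed finite component. It turns the dual lattice into a lattice of the form $\Gamma_g$, with $\mathcal{N}$ replaced by its dual. We unfold as in \eqref{unfold}. The finite integral is $L(s,\widetilde{\pi} \times \pi)$ times a fixed Laurent polynomial in finitely many $p^{-s}$, so its coefficients are nonnegative and satisfy \eqref{trivialbound}. For each $g \in G$, the sum over $k$ is therefore $O(|\det g|)$. By \eqref{measure} and the invariance of the norm, the integral is $O(\|W\|^2)$ times the volume of a ball of radius $1/Q$.
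\end{proof}

\begin{proof}[Proof of Proposition \ref{sumprop}]
Define $R$ by $Y = R^{nd}T^{\vartheta}$, and choose $r$ with $2/(r+1) \leq \e/(nd)$. Then $R\alpha/H \geq H$. Fix nonzero nonnegative smooth functions $\Phi$, supported near $e_n$, and $\omega_1$, supported in $[1,2]$. For $g \in \mathcal{X}$, let $\ell_g(W') = \phi_{W'}'(g)$ and
\[v_g = \sum_{x \in R^{-1}\Gamma_g^+} \Phi(x) \, U_x \, w(\ell_g,g_x) \in \cV.\]
We compute
\[I = \int_{\mathcal{X}} |\det g|^{it}\omega_1(|\det g|) \, \phi_{v_g}(g) \, dg\]
in two ways.

First, we insert the definition of $w$ and apply \eqref{unfold} for each $\zeta$. Write the archimedean variable as $Rpg_x$. Its determinant has absolute value $Yy(p)|\det g_x|$, and the product of the two Whittaker functions there is
\[\Phi(x)\left(y(p)|\det g_x|\right)^{-it}|W_{\zeta}(p)|^2.\]
The measure $|W_{\zeta}(p)|^2 \, dp$ is $\chi(b)^2 \, db$ on $p = ab$, independently of $\zeta$. The integral over $\zeta$ contributes a constant times $T^{\vartheta}$, and $d(Rx) = R^{nd} \, dx$. So \eqref{measure} shows that $I$ is a fixed positive multiple of $Y^{it}\Sigma(Y)$, where
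\[\Omega(u) = \iint \frac{\Phi(x)\chi(b)^2}{|\det bg_x|} \, \omega_1\left(\frac{|\det bg_x|}{u}\right) db \, dx.\]

Second, we claim that if $Q$ is a sufficiently small constant multiple of $R\alpha/H$, then
\begin{equation}\label{vgbound}
\|v_g\|_{m_0} \ll R^{nd}\left(H^{-2^{-r-1}} + n_Q(g)\right)\cK(g)^{1/2}.
\end{equation}
By Poisson summation with a band-limited majorant, a fixed ball contains $O(R^{nd}(1+n_Q(g)))$ points of $R^{-1}\Gamma_g^+$. By Lemmata \ref{algebralemma} and \ref{slowlemma}, each term of $v_g$ has norm $O(\cK(g)^{1/2})$. This proves \eqref{vgbound} when $n_Q(g) \geq 1$.

If $n_Q(g) = 0$, then by transference the covering radius of $R^{-1}\Gamma_g$ is at most $\alpha/H$. Write $\Phi = \sum_i \Phi_i$, where $\Phi_i$ is bounded, has Lipschitz constant $O(H)$, and is supported in a ball of radius $1/H$ about a point $x_i$, these points being spaced $\gg 1/H$ apart. Choose $z_i = x_i+O(1/H)$ with $\alpha z_i \in R^{-1}\Gamma_g$. In the sum weighted by $\Phi_i$, replace $x$ by $x+j\alpha z_i$ and average over $1 \leq j \leq M$.

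Since $M\alpha \leq H^{-2}$, Lemma \ref{slowlemma} allows us to undo this shift in $\Phi_i$ and in $w$, at a total cost of $O(R^{nd}H^{-1}\cK(g)^{1/2})$. What remains is
\[\sum_i \sum_{x \in R^{-1}\Gamma_g^+} \Phi_i(x)\left(\frac{1}{M}\sum_{j=1}^{M} U_{x+j\alpha z_i}\right) w(\ell_g,g_x),\]
and Proposition \ref{weylprop} completes the proof of \eqref{vgbound}.

Lemma \ref{kernellemma} now gives $I \ll R^{nd}T^{\vartheta}(H^{-2^{-r-1}}+Q^{-nd}) \ll YH^{-2^{-r-1}}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{secondthm}]
Let $\widehat{\Omega}(s) = \int_0^{\infty} \Omega(u)u^{s-1} \, du$, which is positive for real $s$. Mellin inversion and the convexity bound give
\[\Sigma(Y) = c_0 \widehat{\Omega}(1-it)Y^{1-it} + O(T^A Y^{1/2})\]
for some $A > \vartheta$, where $c_0$ is the residue of $L^S(s,\pi \times \widetilde{\pi}')$ at $s = 1$. We use this for $Y \geq T^{4A}$ to continue the Mellin transform of $\Sigma$. As $\widehat{\Omega}$ decays rapidly, we obtain
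\[\widehat{\Omega}(\sigma)L^S(\sigma+it,\pi \times \widetilde{\pi}') = \int_0^{T^{4A}} \Sigma(Y)Y^{-\sigma} \, \frac{dY}{Y} + O(1)\]
for $3/4 \leq \sigma \leq 1$. By \eqref{trivialbound} and Proposition \ref{sumprop}, the right-hand side is
\[\ll \left(T^{(\vartheta+\e)(1-\sigma)} + T^{4A(1-\sigma)-\eta}\right)\log T.\]
The Euler factors at $S$ are bounded near $\sigma = 1$, so \eqref{edgebound} holds for sufficiently small $\delta$. The functional equation and the Phragm\'en--Lindel\"of principle on $\delta \leq \sigma \leq 1-\delta$ then give \eqref{subconvex} for any $\delta' < \delta(nd/2-\e)$.
\end{proof}

\section{Proof of Theorem \ref{mainthm}}

Write $L(s) = L(s,\pi \times \widetilde{\pi})$. The Dirichlet coefficients $\Lambda_{\pi \times \widetilde{\pi}}(\fa)$ of $-L'/L$ are nonnegative, and $L(s)$ has no zeroes with $\sigma \geq 1$. We use the standard estimates for its zeroes in \cite[Chapter 5]{IK}. Following \cite{HB}, let
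\[\varphi(u) = 1-5u^2+5u^3-u^5 = (1-u)^3(1+3u+u^2)\]
for $0 \leq u \leq 1$, and let $\varphi(u) = 0$ for $u > 1$. The function $\varphi(|u|)$ is a multiple of the convolution square of $\max(1/4-u^2,0)$. It is therefore log-concave and has nonnegative Fourier transform. It follows that
\[\Psi(z) = \int_0^1 \varphi(u)e^{zu} \, du = -\frac{1}{z} + \frac{10}{z^3} + \frac{30}{z^4} + \frac{30(z-2)^2 e^z - 120}{z^6}\]
has nonnegative real part for $\Re(z) \leq 0$. We record that
\[\Psi(0) = \tfrac{5}{12}, \quad \Psi(1) = 0.54845\ldots, \quad \Psi(3) = 1.06936\ldots, \quad \Psi(4) = 1.59369\ldots.\]
For a large parameter $\cL$ and $0 \leq \mu \leq 4$, put $s = 1-\mu/\cL+i\tau$ and
\[K(\tau) = \frac{1}{\cL}\Re\sum_{\fa} \frac{\Lambda_{\pi \times \widetilde{\pi}}(\fa)}{N(\fa)^s}\varphi\left(\frac{\log N(\fa)}{\cL}\right).\]

\begin{lemma}[{Cf.~\cite[Lemma 5.2]{HB}}]\label{HBlemma}
For every $\e > 0$, there exists $\delta_0 \in (0,1)$ such that, as $\cL \to \infty$ with $\log(|\tau|+3) \ll \cL$,
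\begin{multline*}
K(\tau) \leq \Re\Psi((1-s)\cL) - \sum_{|\rho-1-i\tau| \leq \delta_0} \Re\Psi((\rho-s)\cL) \\
+ \left(\frac{\vartheta}{2}+\e\right)\frac{\log(|\tau|+3)}{\cL} + o(1),
\end{multline*}
where $\rho$ runs over the zeroes of $L(s)$.
\end{lemma}

\begin{proof}
Put $Z(s) = (s-1)L(s)/s$, $s_0 = 1+i\tau$, and
\[E(s) = \frac{Z'}{Z}(s) - \sum_{|\rho-s_0| \leq \delta_0} \frac{1}{s-\rho}.\]
The function $\Psi_0(z) = \Psi(z)+1/z$ is $O(|z|^{-2})$ when $\Re(z)$ is bounded above. The sum defining $K(\tau)$ equals
\[\frac{1}{2\pi i}\int_{(2)} -\frac{L'}{L}(w) \, \cL\Psi_0((w-s)\cL) \, dw.\]
We move the contour to the left. The zeroes with $|\rho-s_0| > \delta_0$ contribute $O_{\delta_0}(1)$, so that
\[K(\tau) = \Re\Psi((1-s)\cL) - \sum_{|\rho-s_0| \leq \delta_0} \Re\Psi((\rho-s)\cL) - \frac{\Re E(s)}{\cL} + o(1).\]
The Hadamard factorisation gives $E' \ll_{\delta_0} \log(|\tau|+3)$ near $s_0$, and hence $E(s) = E(s_0)+O_{\delta_0}(1)$.

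Let $\delta < 1/2$ be as in Theorem \ref{secondthm}. The differentiated Jensen formula \cite[Lemma 3.2]{HB} states that
\[\Re\frac{Z'}{Z}(s_0) = \sum_{|\rho-s_0| < \delta} \Re\left(\frac{1}{s_0-\rho} - \frac{s_0-\rho}{\delta^2}\right) + \frac{1}{\pi\delta}\int_0^{2\pi} \cos\theta \log|Z(s_0+\delta e^{i\theta})| \, d\theta.\]
The right half of the circle contributes $O_{\delta}(1)$, by the Euler product. By \eqref{edgebound}, the left half contributes at least $-\frac{1}{2}(\vartheta+\e)\log(|\tau|+3) - o(\cL)$. Every term of the sum is nonnegative, and we discard those with $|\rho-s_0| > \delta_0$. In the others, the quantities $(s_0-\rho)/\delta^2$ total $O(\delta_0\delta^{-2}\log(|\tau|+3))$. Taking $\delta_0$ small gives the required lower bound for $\Re E(s_0)$.
\end{proof}

Define $p_k = p_{-k}$ by $|1+2e^{i\theta}+2e^{2i\theta}+e^{3i\theta}|^2 = \sum_k p_k e^{ik\theta}$. Thus $(p_0,p_1,p_2,p_3) = (10,8,4,1)$, $p_k = 0$ for $k \geq 4$, and $\sum_k p_k = 36$. For $\nu \in \R$, set
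\[J_k = \Re\left((p_{k-1}+p_{k+1})\Psi(\mu-1+i\nu) - p_k\Psi(\mu+i\nu)\right).\]

\begin{lemma}\label{numericlemma}
For $1 \leq \mu \leq 4$ and all real $\nu$, we have
\[10\Psi(0) + 16\Psi(\mu-1) - 10\Psi(\mu) \geq 5.339,\]
as well as $J_1 \geq -1.12$, $J_2 \geq -1.05$, $J_3 \geq -0.89$, and $J_4 \geq -0.66$.
\end{lemma}

\begin{proof}
The derivative of the first expression is $\int_0^1 u\varphi(u)e^{\mu u}(16e^{-u}-10) \, du$. Its product with $(8/5)^{-\mu}$ is decreasing in $\mu$. The minimum therefore occurs at $\mu = 1$ or $\mu = 4$, where the values are $5.348\ldots$ and $5.339\ldots$.

Next, $e^{-(4-\mu)u}\cos\nu u$ is an average of the functions $\cos\nu'u$, so we may take $\mu = 4$. Then $J_k = \int_0^1 f_k(u)\cos\nu u \, du$, where $f_k = \varphi q_k$ and
\[q_1 = 14e^{3u}-8e^{4u}, \quad q_2 = 9e^{3u}-4e^{4u}, \quad q_3 = 4e^{3u}-e^{4u}, \quad q_4 = e^{3u}.\]
We have $q_1 \leq 8$ and $q_4 \geq 1$. As $\Re\Psi(i\nu) \geq 0$, it follows that
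\[J_1 \geq 14\Psi(3)-8\Psi(4)-8\Psi(0) > -1.12, \qquad J_4 \geq \Psi(0)-\Psi(3) > -0.66.\]

Suppose that $f \geq 0$ increases on $[0,u_0]$ and decreases afterwards. Comparing $f$ with the nonincreasing function $f(\max(u,u_0))$, and using $\sin x/x \geq -0.22$, we find that
\[\int_0^1 f(u)\cos\nu u \, du \geq -0.22\int_0^1 f(u) \, du - 1.22\int_0^{u_0} (f(u_0)-f(u)) \, du.\]
This applies to the log-concave functions $\max(f_2,0)$ and $f_3$. Rounded down, their values are
\[\begin{array}{c|ccccc}
u & 0 & 0.1 & 0.2 & 0.3 & 0.4 \\ \hline
f_2 & 5 & 5.90 & 6.29 & 6.04 & \\
f_3 & 3 & 3.73 & 4.25 & 4.44 & 4.24
\end{array}\]
while $0 < (\log f_2)'(0.2) < 0.14$ and $0 < (\log f_3)'(0.3) < 0.02$. So their maxima are attained in $[0.2,0.3]$ and $[0.3,0.4]$, and are at most $6.39$ and $4.46$. The integrals over $[0,u_0]$ are thus at most $0.198$ and $0.242$.

Finally, $\int_0^1 f_2 < 3.25$ and $\int_0^1 f_3 < 2.684$. The negative part of $f_2$ is supported in $[0.81,1]$ and is at most $190(1-u)^3$, so its integral is less than $0.07$. These estimates give the bounds for $J_2$ and $J_3$.
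\end{proof}

\begin{proof}[Proof of Theorem \ref{mainthm}]
Let $\lambda = \liminf(1-\beta)\log\gamma$, taken over the zeroes $\rho = \beta+i\gamma$ with $\gamma \to \infty$. By \eqref{HTregion}, $\lambda > 0$, and we may suppose that $\lambda$ is finite. We shall prove that
\begin{equation}\label{target}
\kappa = \frac{\lambda\vartheta}{2} \geq 0.0729.
\end{equation}
This means that $\lambda \geq 0.2916/(n(n-1)d)$, which gives the region \eqref{mainregion}.

Let $\rho$ run through a sequence of zeroes attaining $\lambda$, and take $\cL = 1/(1-\beta)$. We pass to subsequences freely, and we let $\e \to 0$ slowly in Lemma \ref{HBlemma}. The logarithmic term there is at most $\kappa+o(1)$ for $|\tau| \leq \gamma\log\gamma$, and is $o(1)$ for bounded $\tau$.

Remove one copy each of $\rho$ and $\overline{\rho}$ from the zeroes. Let $\mu(C)$ be the minimum of $4$ and the numbers $(1-\beta')\cL$, where $\beta'+i\gamma'$ runs over the remaining zeroes with $|\gamma'| \leq C\gamma$. This is nonincreasing in $C$. By the definition of $\lambda$, it is at least $1-o(1)$ for $C \leq \log\gamma$. If $\mu \leq \mu(C)$ and $|\tau|+1 \leq C\gamma$, then any of the remaining zeroes may be discarded in Lemma \ref{HBlemma}. Note also that $\Psi(z) \to 0$ as $|\Im(z)| \to \infty$ in a vertical strip.

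Suppose first that $\mu(6) = 4$, and take $\mu = 4$. Write
\[|1+2e^{i\theta}+3e^{2i\theta}+3e^{3i\theta}+2e^{4i\theta}+e^{5i\theta}|^2 = \sum_j a_j e^{ij\theta},\]
so that $a_j \geq 0$, $a_0 = 28$, $a_{\pm 1} = 25$, and $\sum_j a_j = 144$. Then
\[0 \leq \sum_j a_j K(j\gamma) \leq 28\Psi(4) - 50\Psi(3) + 116\kappa + o(1),\]
which gives $\kappa > 0.076$.

Suppose instead that $\mu(6) < 4$. By the pigeonhole principle, there exists $C \in [6,\log\gamma-4]$ with $\mu(C)-\mu(C+4) = o(1)$. Take $\mu = \mu(C+4)$. There is a remaining zero with $0 \leq \gamma' \leq C\gamma$ and $(1-\beta')\cL = \mu+o(1)$. Since $\beta' \to 1$, we have $\gamma' \to \infty$. Write $\gamma' = k\gamma+\nu/\cL$, where $k$ is the integer nearest to $\gamma'/\gamma$. The nonnegativity of $(1+\cos\theta')\sum_j p_j e^{ij\theta}$ implies that
\[\sum_j p_j\left(K(j\gamma) + K(\gamma'+j\gamma)\right) \geq 0.\]
We apply Lemma \ref{HBlemma}, retaining the pole and $\rho,\overline{\rho}$ in every term, and retaining $\beta'+i\gamma'$ in the term $K(\gamma')$ only.

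If $|\nu| \to \infty$ or $k \geq 5$, this gives
\[10\Psi(0) + 16\Psi(\mu-1) - 10\Psi(\mu) \leq 62\kappa + o(1).\]
Otherwise, $\nu$ is bounded and $1 \leq k \leq 4$. Then $\gamma'-k\gamma$ is bounded, and we obtain
\[10\Psi(0) + 16\Psi(\mu-1) - 10\Psi(\mu) + J_k \leq (62-p_k)\kappa + o(1).\]
In every case, Lemma \ref{numericlemma} shows that
\[\kappa \geq \min\left\{\frac{4.219}{54},\frac{4.289}{58},\frac{4.449}{61},\frac{4.679}{62}\right\} > 0.0729.\]
This proves \eqref{target}.

It remains to prove the lower bound. Put $\sigma_1 = 1+1/\log|t|$ and $s_1 = \sigma_1+it$. For $\sigma \geq \sigma_1$, the nonnegativity of the coefficients gives $|L(s)| \geq 1/L(\sigma) \gg 1/\log|t|$, as well as $\frac{L'}{L}(s_1) \ll \log|t|$.

Now let $s$ lie in \eqref{mainregion} with $\sigma \leq \sigma_1$. Since $0.29 < 0.2916$, every zero with $|\gamma-t| \leq 1$ satisfies $\sigma-\beta \gg 1/\log|t|$, and hence $\Re\frac{1}{s-\rho} \ll \Re\frac{1}{s_1-\rho}$. We use the formula
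\[\frac{L'}{L}(s) = \sum_{|\gamma-t| \leq 1} \frac{1}{s-\rho} + O(\log|t|)\]
at both $s$ and $s_1$ to deduce that $\Re\frac{L'}{L}(s) \ll \log|t|$. Integrating from $s$ to $s_1$ gives $|L(s)| \gg |L(s_1)| \gg 1/\log|t|$.
\end{proof}

\end{document}
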